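\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\demo}{\noindent\textit{Proof. }}
\newcommand{\fin}{\hfill $\Box$\vskip 0.2cm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{\bf Tori as Limit Sets of Linear Switched Systems: the Worst Input Is Not Almost Always Periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
This paper deals with the worst-case behaviour of continuous-time linear switched systems. In dimension at most three the maximal growth rate is known to be attained by a periodic input. We prove that in every dimension $d\geq 4$, and for any number $p\geq 2$ of matrices, this fails on a set of systems of positive Lebesgue measure. The continuous-time counterpart of the generic finiteness conjecture is therefore false.

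We also describe all the limit sets of these systems, once they are placed on the boundary of stability. They are the multiples of a single torus, which carries a quasi-periodic extremal motion and whose dimension can be made arbitrarily large with $d$. Lastly we find the exact power law by which periodic inputs approach the maximal growth rate.
\end{abstract}

\section{Introduction.}

Consider a tuple $\B=(B_1,\dots,B_p)$ of real $d\times d$ matrices and the switched system
\begin{equation}\label{system}
\dot x=B_{u(t)}x .
\end{equation}
Its stability under arbitrary switching is governed by the largest exponential growth rate $\lambda(\B)$ of its trajectories. Subtracting $\lambda(\B)I$ from the matrices puts the system on the boundary of stability. If they have no nontrivial common invariant subspace, they then share a non strict Lyapunov norm \cite{Bar}. Hence the questions studied by Balde and Jouan \cite{BJ} for a non strict quadratic Lyapunov function (see also \cite{BJN}) arise for almost every system: which inputs prevent the convergence to the origin, and which $\omega$-limit sets do they produce?

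In low dimension some periodic input, possibly constant, always attains $\lambda(\B)$. The explicit planar criteria \cite{Bos,BBM} rest on this fact. For $d=3$ a proof was sketched by Pyatnitskiy and Rapoport \cite{PR}, and a complete one was given by Bochi and Morris \cite{BM}. Shorten, Wirth, Mason, Wulff and King \cite{SWMWK} asked whether periodic inputs decide stability in every dimension. Morris \cite{Mor25} recently answered in the negative. His example consists of four $4\times4$ matrices, and is the tensor product of two independently switched planar systems with incommensurable periods.

Tensor products form a null set, so periodic inputs might still suffice for almost every system. This is what is expected in discrete time. There the finiteness conjecture of Lagarias and Wang \cite{LW} is false \cite{BoMa}, but Maesumi \cite{Mae} conjectured that it holds for Lebesgue almost every tuple, and experiments support this (see \cite{BL}).

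We show that in continuous time this expectation is wrong. \emph{For $d\geq4$ and $p\geq2$ there is a set of tuples of positive Lebesgue measure for which no periodic input attains $\lambda(\B)$} (Theorem \ref{threshold}). More precisely, let $k\geq1$ and $d\geq 2^{k+1}$. For a set of tuples of positive measure, $\lambda(\B)$ is attained by a quasi-periodic signal with $k+1$ frequencies and a dwell time. On the boundary of stability all the $\omega$-limit sets are then multiples of one torus of dimension $k+1$, and inputs of period $T$ approach $\lambda(\B)$ at best like $T^{-2-2/k+o(1)}$ (Theorem \ref{main}).

The mechanism is a parametric resonance. We attach $k$ oscillators to a planar switched system, drive them by the same input, and couple them to that input with strength $\varepsilon$. Modulating the switching times with amplitude $\eta$, in phase with one oscillator, costs about $\eta^2$ in the planar factor and gains about $\varepsilon\eta$ in the oscillator. The worst input therefore carries all the frequencies. We then prove that this motion survives, and remains the worst one, for many perturbations that destroy the product structure. Tensor products are used as in \cite{Mor25}. The persistence is a result of KAM type. Its proof adapts Moser's adjustment of parameters \cite{Mos} and the parameterization method \cite{LGJV,FLS} to the equations of optimal switching. The optimality is analogous to the minimizing property of KAM tori in Lagrangian dynamics \cite{Mat}.

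The systems are defined in Section \ref{systems}. Sections \ref{kam} and \ref{criterion} provide the two tools, a persistence result and a criterion of optimality. They are applied to product systems in Section \ref{product} and to their perturbations in Section \ref{perturbed}. The main results are in Sections \ref{limitsets} and \ref{applications}.

\section{The systems under consideration}\label{systems}

\subsection{Inputs and growth rates}

An \emph{input} is a measurable function $u$ from $[0,+\infty[$ into the simplex $\{u_i\geq0,\ \sum u_i=1\}$ of $\R^p$, and $B_u=\sum u_iB_i$. A \emph{switching signal} is a piecewise constant input with values in the vertices, which we call the modes $1,\dots,p$. It is \emph{quasi-periodic with $n$ frequencies} if it is obtained by evaluating, along an orbit of a minimal linear flow of $\T^n=\R^n/2\pi\Z^n$, a function that is continuous outside a closed null set.

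The solutions of (\ref{system}) are written $\Phi_u(t)x$, and $\Omega_u(x)$ is the $\omega$-limit set of such a solution. We set
$$
\lambda(u)=\limsup_{t\to+\infty}\frac1t\log\norm{\Phi_u(t)},\qquad \lambda(\B)=\sup_u\lambda(u),
$$
and call $u$ \emph{extremal} if $\lambda(u)=\lambda(\B)$. Replacing $\B$ by $\B+sI=(B_i+sI)_i$ adds $s$ to all these rates. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{A planar pair}

Let $e_\tau=(\cos\tau,\sin\tau)^T$ and
$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad A_1=J+\tfrac12S,\quad A_2=J-\tfrac12S .
$$
Along $\dot x=(A_i-\beta I)x$ the polar angle $\tau$ satisfies $\dot\tau=g_i(\tau)$, and $d\log\norm x/d\tau=h_i^*(\tau)$, where
$$
g_{1,2}=1\mp\tfrac12\sin2\tau,\qquad h^*_{1,2}=\frac{\pm\frac12\cos2\tau-\beta}{g_{1,2}} .
$$
The integral $\int_0^{2\pi}\max(h_1^*,h_2^*)\,d\tau$ is positive for $\beta=0$, since $\int h_1^*=0$ in that case, and it decreases to $-\infty$ with $\beta$. We fix $\beta>0$ so that it vanishes. The function
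$$
\sigma=h_1^*-h_2^*=\frac{\cos2\tau-\beta\sin2\tau}{g_1g_2}
$$
is positive at $0$. It has four zeros in $[0,2\pi]$, all simple, namely $a_j^*=a_1^*+(j-1)\pi/2$ with $0<a_1^*<\pi/4$. We set $\gamma_i=g_i(a_1^*)$, so that $\gamma_1<\gamma_2$.

For $a\in\R^4$ close to $a^*$, let $v^a$ be the function of $\tau\in[0,2\pi]$ equal to mode $2$ on $[a_1,a_2[\,\cup\,[a_3,a_4[$ and to mode $1$ elsewhere. Let $r_*(a)$, $\Theta(a)$ and $L(a)$ be the integrals over $[0,2\pi]$ of $h_i^*$, $1/g_i$ and $\gamma_i/g_i$, where $i$ is the mode selected by $v^a$. Then
$$
r_*(a^*)=0,\qquad Dr_*(a^*)=0,\qquad D^2r_*(a^*)=-Q,\quad Q=\operatorname{diag}\abs{\sigma'(a_j^*)}>0 .
$$
For $a=a^*$, each arc between two consecutive switchings begins with angular speed $\gamma_2$ and ends with angular speed $\gamma_1$.

\subsection{The matrices}

We fix $k\geq1$, $d\geq2^{k+1}$ and $p\geq2$, and write $\R^d=(\R^2)^{\otimes(k+1)}\oplus\R^{d-2^{k+1}}$. The factors are numbered from $0$ to $k$. For a $2\times2$ matrix $M$, the operator $M^{(l)}$ acts as $M$ on the factor $l$ of the first summand, and as zero on the second summand. For $\varepsilon\geq0$ and $\xi=(\xi_0,\xi')=(\xi_0,\dots,\xi_k)$, the \emph{product tuple} $\B(\varepsilon,\xi)$ is
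\begin{align*}
B_1&=(\xi_0-\beta)I+A_1^{(0)}+\sum_{l=1}^k(\xi_l\gamma_1J+\varepsilon S)^{(l)},\\
B_2&=(\xi_0-\beta)I+A_2^{(0)}+\sum_{l=1}^k(\xi_l\gamma_2J)^{(l)},\\
B_i&=B_1-I\qquad\mbox{for } i\geq3 .
\end{align*}
On the first summand $\Phi_u(t)$ is a positive scalar times a tensor product of $k+1$ matrices of $SL_2(\R)$. In particular the cone $\Cone$ of nonzero tensors $x_0\otimes\dots\otimes x_k$ is invariant for all inputs.

\subsection{The return map}

Let $\mathbf e=e_0\otimes\dots\otimes e_0$, and let $Y$ be the orthogonal complement in $\R^d$ of the vectors $\mathbf e,J^{(0)}\mathbf e,\dots,J^{(k)}\mathbf e$. For $s\in\R$, $(\tau,\varphi)\in\T\times\T^k$ and small $y\in Y$, put
$$
x=e^s\exp\Big(\tau J^{(0)}+\sum_{l=1}^k\varphi_lJ^{(l)}\Big)(\mathbf e+y).
$$
By the tubular neighbourhood theorem this is a finite covering of a conic neighbourhood of $\Cone=\{y=0\}$. Its deck group $\Gamma$ adds $\pi$ to an even number of the angles. Trajectories in this neighbourhood are always lifted to the covering, and we write $z=(\varphi,y)$.

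For a product tuple and on $\Cone$, the angles $\tau,\varphi_1,\dots,\varphi_k$ are the polar angles of the factors. Thus for a nearby tuple and small $y$, each mode has an angular speed $\dot\tau=\tilde g_i\in[\frac14,2]$, and $\tau$ can serve as time. With the new \emph{control} $v_i=u_i\tilde g_i/\sum_j u_j\tilde g_j$, which again lies in the simplex, the system becomes
$$
\frac{dz}{d\tau}=\sum_iv_if_i(\tau,z),\qquad \frac{ds}{d\tau}=\sum_iv_ih_i(\tau,z).
$$
A \emph{turn} is a piece of trajectory along which $\tau$ goes from $0$ to $2\pi$. For a turn starting at $z$ with control $v$, we denote by $F(z,v)=(F^\varphi,F^y)$ the final value of $z$, and by $r(z,v)$ the increment of $s$. The angles $\varphi$ are here followed continuously in $\R^k$.

The system is linear in $v$. By the variational equations, $F$ and $r$ are therefore smooth in $(z,v,\B)$, with bounded derivatives when $v$ is measured in the $L^1$ norm. We write $F(z,a)$ and $r(z,a)$ when $v=v^a$. These functions are real analytic in $(z,a,\B)$.

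For a product tuple $F^y$ vanishes on $\{y=0\}$. We can then drop the variable $y$, and we call the result the \emph{restricted system}. For $\varepsilon=0$ it is given by
\begin{equation}\label{integrable}
F(\varphi,a)=\varphi+L(a)\xi',\qquad r(\varphi,a)=r_*(a)+\xi_0\Theta(a).
\end{equation}

\section{Stationary tori and their persistence}\label{kam}

In this section $F$ and $r$ are real analytic functions of $(z,a,\xi)$, with $F-(\varphi,0)$ and $r$ periodic in $\varphi$. The space $Y$ may be $\{0\}$.

We fix a compact set $\mathcal D\subset[1,2]^k$ of positive measure, and $c_0>0$, such that every $\alpha\in\mathcal D$ satisfies
\begin{align}
\abs{e^{ij\cdot\alpha}-1}&\geq c_0\abs j^{-k-1} &&\mbox{for all } j\in\Z^k\setminus\{0\},\label{dio1}\\
\inf_{q\geq1}\ q^{b}\dist(q\alpha,2\pi\Z^k)&>0 &&\mbox{for all } b>1/k .\label{dio2}
\end{align}
Such a set exists by the Borel--Cantelli lemma.

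We consider functions $f$ of $\theta\in\T^k$ that depend on the parameter $\alpha\in\mathcal D$, are real for real $\theta$, and are holomorphic in a strip $\abs{\operatorname{Im}\theta}<\rho$. The norm $\norm f_\rho$ is the sum of the supremum of $\abs f$ and of the Lipschitz constant of $f$ with respect to $\alpha$. The mean of $f$ is $\mean f$, its derivative in $\theta$ is $Df$, and $f^+(\theta)=f(\theta+\alpha)$.

We say that a linear operator has \emph{finite loss} if its norm from $\norm\cdot_\rho$ to $\norm\cdot_{\rho-\varsigma}$ is bounded by a constant times a fixed power of $1/\varsigma$. By Cauchy's estimates $f\mapsto Df$ and $f\mapsto f^+$ have finite loss. By (\ref{dio1}) and Fourier series, so has the map that sends $f$ to the solution of mean zero of
\begin{equation}\label{cohom}
g^+-g=f-\mean f .
\end{equation}

\subsection{The equations}

The unknown is $U=(X,a,P,w,\xi)$. Here $X(\theta)=(\varphi(\theta),y(\theta))$ is a state, $a(\theta)\in\R^4$ gives the switching angles, $P(\theta)=(P_\varphi,P_y)$ is a covector, $w(\theta)$ is a scalar, and $\xi\in\R^{k+1}$ depends only on $\alpha$. The functions $\varphi-\theta,y,a,P,w$ are periodic, and the norm of $U$ is that of these functions and of $\xi$. Let $H=r+P^+\cdot F$. Its partial derivatives are taken with $P^+$ fixed, and everything is evaluated at $(X,a,\xi)$. The \emph{error} $E(U)$ has the components
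\begin{align*}
E_0&=r+P^+\cdot(F-X^+)+w^+-w, & E_1&=F-X^+, & E_2&=H_a,\\
E_3&=H_y-P_y, & E_4&=DX^TP-Dw .
\end{align*}
A \emph{stationary torus} is a solution of $E(U)=0$ for which $D\varphi$ is everywhere invertible.

In that case $\varphi$ is a diffeomorphism of $\T^k$, and each $z$ is uniquely written $z=X(\theta)+(0,\nu)$ with $\nu\in Y$. We put
\begin{equation}\label{defG}
W(z)=w(\theta)+P_y(\theta)\cdot\nu,\qquad G=r+W\circ F-W .
\end{equation}
The equation $E_4=0$ says that the gradient of $W$ at $X(\theta)$ is $P(\theta)$. The other equations say that
\begin{equation}\label{stationary}
F=X(\theta+\alpha),\quad G=0,\quad G_a=0,\quad G_y=0\qquad\mbox{at }(X(\theta),a(\theta)).
\end{equation}

\subsection{The linearized equations}

Now let $U$ be arbitrary, with $D\varphi$ invertible. Differentiating $E_0$ and $E_4$ gives
\begin{align*}
DX^T(H_z-P)&=DE_0-Da^TE_2-(DP^+)^TE_1+E_4^+-E_4,\\
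DX^TDP-DP^TDX&=DE_4-(DE_4)^T .
\end{align*}
The $y$-component of $H_z-P$ is $E_3$. So the first identity expresses the whole vector $H_z-P$ linearly in terms of $E$, $E^+$ and $DE$.

We look for a correction of the form
\begin{gather*}
\delta X=DX\psi+(0,\hat y),\qquad \delta a=Da\,\psi+\hat a,\qquad \delta P=DP\psi+\hat P,\\
\delta w=P\cdot\delta X+\hat w,\qquad \delta\xi=\hat\xi,
\end{gather*}
and we set $b=\psi^+-\psi$. Let $\equiv$ denote equality up to terms that are bilinear in $(E,E^+,DE)$ and in the correction. The first variation of $E$ is
\begin{align}
\delta E_0&\equiv H_\xi\cdot\hat\xi+\hat w^+-\hat w,\label{l0}\\
\delta E_1&\equiv F_y\hat y+F_a\hat a+F_\xi\hat\xi-DX^+b-(0,\hat y^+),\label{l1}\\
\delta E_2&\equiv H_{ay}\hat y+H_{aa}\hat a+H_{a\xi}\hat\xi+F_a^T(\hat P^++DP^+b),\label{l2}\\
\delta E_3&\equiv H_{yy}\hat y+H_{ya}\hat a+H_{y\xi}\hat\xi+F_y^T(\hat P^++DP^+b)-\hat P_y,\label{l3}\\
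\delta E_4&\equiv DX^T\hat P-(DP_y)^T\hat y-D\hat w .\label{l4}
\end{align}
Indeed, the terms omitted in (\ref{l0}) are $(H_z-P)\cdot\delta X+E_2\cdot\delta a+\delta P^+\cdot E_1$. In (\ref{l1})--(\ref{l3}) they are $DE_j\,\psi$, and in (\ref{l4}) the term $(DX^TDP-DP^TDX)\psi$ is omitted.

Let $\mathcal L(b,\hat y,\hat a,\hat P)$ be the right-hand side of (\ref{l1})--(\ref{l4}) for $\hat\xi=0$ and $\hat w=0$. This operator involves multiplications and the shift, but no derivative of the unknowns.

Suppose that $\mathcal L$ is invertible. Given $\hat\xi$, choose $\hat w$ of mean zero so that (\ref{l0}) is constant. Then choose $(b,\hat y,\hat a,\hat P)$ so that (\ref{l1})--(\ref{l4}) vanish. This defines a square matrix $\mathsf M$ of size $k+1$ by
$$
\mathsf M\hat\xi=\big(\mean{H_\xi}\cdot\hat\xi,\ \mean b\big).
$$

\begin{definition}
We say that $U$ is nondegenerate of width $\rho$ if it has finite norm in a strip wider than $\rho$, and if $D\varphi$, $\mathcal L$ and $\mathsf M$ have inverses bounded uniformly in $\alpha\in\mathcal D$. For $D\varphi$ and $\mathcal L$, the bound is required for the supremum norm, uniformly on all strips of width at most $\rho$.
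\end{definition}

\begin{proposition}\label{persistence}
Let $U_0$ be a stationary torus for $(F_0,r_0)$, nondegenerate of width $\rho_0$. Assume that $(F_0,r_0)$ is holomorphic and bounded (modulo periods) in a fixed complex neighbourhood of the closure of the values of $(X,a,\xi)$ on that strip. Let $(F,r)$ be holomorphic and within $\eta$ of $(F_0,r_0)$ in this neighbourhood. If $\eta$ is small enough, then $(F,r)$ has a stationary torus $U$, nondegenerate of width $\rho_0/2$, with
$$
\norm{U-U_0}_{\rho_0/2}\leq C\eta .
$$
It can be chosen to depend continuously on $(F,r)$.
\end{proposition}

\demo Let $\rho\in[3\rho_0/4,\rho_0]$. Suppose that $U-U_0$ and its first two derivatives are small for $\norm\cdot_\rho$. The shift is an isometry for the supremum norm, so $\mathcal L$ remains invertible, by a Neumann series. Its inverse has finite loss, because
$$
\mathcal L_\alpha^{-1}-\mathcal L_{\alpha'}^{-1}=\mathcal L_\alpha^{-1}(\mathcal L_{\alpha'}-\mathcal L_\alpha)\mathcal L_{\alpha'}^{-1}.
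$$
The matrix $\mathsf M$ can be computed in a fixed narrower strip. Hence it stays close to its initial value, and its inverse is bounded and Lipschitz in $\alpha$.

We now make the right-hand sides of (\ref{l0})--(\ref{l4}) equal to $-E$. For a given $\hat\xi$, we solve the first equation up to a constant by (\ref{cohom}), and the other four by $\mathcal L^{-1}$. The remaining conditions
$$
\mean{E_0}+\mean{H_\xi}\cdot\hat\xi=0,\qquad\mean b=0
$$
form an affine system in $\hat\xi$ with matrix $\mathsf M$. Once it is solved, $\psi$ is obtained from $b$ by (\ref{cohom}).

All these operations have finite loss. The error of $U+\delta U$ consists of the omitted bilinear terms and of Taylor remainders of order two. So there is an exponent $\kappa$ such that
$$
\sum_{i=0}^2\norm{D^i\delta U}_{\rho-\varsigma}\leq C\varsigma^{-\kappa}\norm{E(U)}_\rho,\qquad
\norm{E(U+\delta U)}_{\rho-\varsigma}\leq C\varsigma^{-\kappa}\norm{E(U)}_\rho^2 .
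$$
We iterate from $U_0$, with $\rho_{j+1}=\rho_j-2^{-j-3}\rho_0$. The errors satisfy $\eta_0\leq C\eta$ and $\eta_{j+1}\leq C^{j+1}\eta_j^2$, whence $\eta_j\leq(C'\eta)^{2^j}$. For small $\eta$, the corrections and their first two derivatives thus have total size $O(\eta)$. This justifies the smallness assumption at each step. The iterates converge in the strip of width $3\rho_0/4$ to a nondegenerate solution. Each iterate is continuous in $(F,r)$, and the convergence is uniform.
\fin

\section{A criterion of optimality}\label{criterion}

Equations (\ref{stationary}) only concern displacements of the four switching angles. We need a comparison with all controls.

Let $U$ be a stationary torus for one of the systems of Section \ref{systems}, restricted or not, and let $\theta\in\T^k$. The derivative of $v\mapsto G(X(\theta),v)$ at $v^{a(\theta)}$ is
$$
\delta v\longmapsto\int_0^{2\pi}\sum_i\zeta_i\,\delta v_i\,d\tau,\qquad \zeta_i=h_i+\Pi\cdot f_i .
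$$
Here $h_i$ and $f_i$ are evaluated along the turn. The adjoint vector $\Pi$ solves $\Pi'=-\partial_z(h_j+\Pi\cdot f_j)$, where $j$ is the active mode, with $\Pi(2\pi)=P(\theta+\alpha)$.

\begin{lemma}\label{growth}
There exist $\eta_*,c_*>0$, depending only on the planar pair and on $p$, with the following property. Assume that $\eta_*$ bounds
\begin{enumerate}
\item $\abs{a(\theta)-a^*}$;
\item the functions $\zeta_i-h_i^*$ and their derivatives, where $h_i^*=h_1^*-1/g_1$ for $i\geq3$;
\item the second derivative of $v\mapsto G(X(\theta),v)$ for the $L^1$ norm, at every control.
\end{enumerate}
Then $G(X(\theta),v)\leq-c_*\norm{v-v^{a(\theta)}}_1^2$ for every control $v$.
\end{lemma}

\demo Write $a=a(\theta)$. Since $G_{a_j}=\pm(\zeta_1-\zeta_2)(a_j)$, the function $\zeta_1-\zeta_2$ vanishes at the four points $a_j$. It is close to $\sigma$ in the Lipschitz norm, and the zeros of $\sigma$ are simple. Moreover $\zeta_i\leq\zeta_1-\frac12$ for $i\geq3$. Hence, if $i$ is the mode selected by $v^a$ at $\tau$,
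$$
\zeta_i(\tau)-\zeta_{i'}(\tau)\geq c\,\dist(\tau,\{a_1,\dots,a_4\})\qquad\mbox{for all } i'\neq i .
$$
Let $m(\tau)=1-v_i(\tau)\in[0,1]$ and $\bar m=\int m=\frac12\norm{v-v^a}_1$. The set where the above distance is less than $\bar m/16$ has measure at most $\bar m/2$. Therefore the first order term of $G$ is at most $-c\,\bar m^2/32$. For small $\eta_*$ it dominates the Taylor remainder, which is at most $2\eta_*\bar m^2$.
\fin

\section{The product systems}\label{product}

\subsection{The extremal torus}

For the system (\ref{integrable}) we have the stationary torus
$$
X=\theta,\qquad a=a^*,\qquad P=0,\qquad w=0,\qquad \xi=(0,\alpha/L(a^*)).
$$
It is nondegenerate. Indeed $\mathcal L(b,\hat a,\hat P)=(F_a\hat a-b,\,-Q\hat a+F_a^T\hat P^+,\,\hat P)$ is triangular, and $\mathsf M$ is block triangular with diagonal blocks $\Theta(a^*)$ and $L(a^*)I$.

For small $\varepsilon>0$, Proposition \ref{persistence} gives a nondegenerate stationary torus $U$ of the restricted system, at distance $O(\varepsilon)$ from this one. For that system $h_i-h_i^*$ and $W$ are $O(\varepsilon)$, together with their derivatives. So are $\Pi$ and $\Pi'$, whichever mode is active. Thus the three quantities of Lemma \ref{growth} are $O(\varepsilon)$, and the lemma applies.

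The \emph{model trajectory} issued from $X(\theta)$ is the one that starts with $s=-w(\theta)$ and uses the control $v^{a(\theta+n\alpha)}$ during its $n$th turn, $n\geq0$. By (\ref{stationary}), this turn starts at $z=X(\theta+n\alpha)$, $s=-w(\theta+n\alpha)$. Let $\delta(\theta)\in\R^4$ be the vector of the four durations between its first five switchings.

For $0\leq l\leq k$, let $r_l$ be the increment of $\log\norm{x_l}$ during a turn, each factor $x_l$ being transported by its matrix of $SL_2(\R)$. Let $\chi_l$ be the mean of $r_l(X(\theta),a(\theta))$. The next lemma expresses the parametric resonance.

\begin{lemma}\label{resonance}
For small $\varepsilon>0$, and uniformly in $\alpha\in\mathcal D$:
\begin{enumerate}
\item $\chi_l\geq c\varepsilon^2$ for $l=0,\dots,k$;
\item for $l=1,\dots,k$, the coefficient of $e^{2i\theta_l}$ in the Fourier series of $\delta$ has norm at least $c\varepsilon$.
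\end{enumerate}
\end{lemma}

\demo For $l\geq1$ and the control $v^a$, one turn multiplies $x_l$ by a matrix $M_l(a)\in SL_2(\R)$. We have
$$
r=r_*(a)+\xi_0\Theta(a)+\sum_{l\geq1}r_l,\qquad r_l=\log\norm{M_l(a)e_{\varphi_l}} .
$$
For $\varepsilon=0$ the matrix $M_l(a)$ is the rotation of angle $L(a)\xi_l$, which is close to $\alpha_l\in[1,2]$. Hence there is a matrix $K_l$, analytic in $(\varepsilon,\xi_l)$ and equal to $I$ for $\varepsilon=0$, such that $K_lM_l(a^*)K_l^{-1}$ is a rotation. Put $n_l(\varphi)=\log\norm{K_le_{\varphi_l}}$ and
$$
\tilde r_l=r_l+n_l\circ F-n_l=\log\frac{\norm{K_lM_l(a)e_{\varphi_l}}}{\norm{K_le_{\varphi_l}}} .
$$
This function vanishes for $\varepsilon=0$, and also for $a=a^*$.

At $a^*$, the derivative $\partial_{a_j}\tilde r_l$ is the quadratic form of $K_lM_l^{-1}(\partial_{a_j}M_l)K_l^{-1}$, evaluated at a unit vector $e_{\varphi_l}+O(\varepsilon)$. This matrix is traceless, and it is skew-symmetric for $\varepsilon=0$. Along the torus we therefore have
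\begin{equation}\label{expansion}
\partial_a\tilde r_l=\varepsilon m_l(\theta_l)+O(\varepsilon^2),\qquad
\tilde r_l=\varepsilon m_l(\theta_l)\cdot(a-a^*)+O(\varepsilon^3),
\end{equation}
where $m_l(\theta_l)=\mu_le^{2i\theta_l}+\bar\mu_le^{-2i\theta_l}$ for some $\mu_l\in\mathbb C^4$.

Let $R$ be the transition matrix of $x_l$ from $\tau=0$ to $\tau=a_1^*$. It is a rotation up to $O(\varepsilon)$. At $a^*$,
$$
M_l^{-1}\partial_{a_1}M_l=R^{-1}\Big(\frac{\xi_l\gamma_1J+\varepsilon S}{\gamma_1}-\frac{\xi_l\gamma_2J}{\gamma_2}\Big)R=\frac{\varepsilon}{\gamma_1}R^{-1}SR .
$$
So the first component of $\mu_l$ has modulus $1/(2\gamma_1)$.

With $\widetilde W=W-\sum n_l$ we can write
$$
G=r_*+\xi_0\Theta+\sum_{l\geq1}\tilde r_l+\widetilde W\circ F-\widetilde W .
$$
Along the torus, $r_*$ and the $\tilde r_l$ are $O(\varepsilon^2)$ in a fixed complex strip. The mean of the equation $G=0$ gives $\xi_0=O(\varepsilon^2)$. Then (\ref{cohom}) shows that the gradient of $\widetilde W$ is $O(\varepsilon^2)$. The equation $G_a=0$ now reads
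\begin{equation}\label{angles}
a(\theta)=a^*+\varepsilon\,Q^{-1}\sum_{l=1}^km_l(\theta_l)+O(\varepsilon^2).
\end{equation}
The functions $r_l$ and $\tilde r_l$ have the same mean along the torus. By (\ref{expansion}) and (\ref{angles}),
$$
\chi_l=\varepsilon^2\mean{m_l\cdot Q^{-1}m_l}+O(\varepsilon^3)\geq c\varepsilon^2\qquad(l\geq1).
$$
Since $r_0=r_*+\beta\Theta$, we also have $\chi_0=\beta\Theta(a^*)+O(\varepsilon)$. This proves the first assertion.

Let $(q_1,\dots,q_4)=Q^{-1}\mu_l$ and $q_5=e^{2i\alpha_l}q_1$. By (\ref{angles}) and the values of the angular speed at the two ends of an arc, the coefficient of $e^{2i\theta_l}$ in $\delta_j$ is
$$
\varepsilon\,(q_{j+1}/\gamma_1-q_j/\gamma_2)+O(\varepsilon^2).
$$
Choose $j$ so that $\abs{q_{j+1}}$ is maximal. As $\gamma_1<\gamma_2$, the second assertion follows.
\fin

We now fix $\varepsilon>0$ small enough for Lemma \ref{resonance} and for the following three properties, in which the quantities to be bounded are $O(\varepsilon)$.
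\begin{itemize}
\item[(P1)] The hypotheses of Lemma \ref{growth} hold with $\eta_*/2$.
\item[(P2)] The Lipschitz constant of $\alpha\mapsto L(a^*)\xi'-\alpha$ is at most $1/4$.
\item[(P3)] For each $\tau\in[0,2\pi]$, the value of $\varphi-\theta$ at the angle $\tau$, along the model turn issued from $X(\theta)$, is a $1/4$-Lipschitz function of $\theta$.
\end{itemize}
We denote by $\B^\alpha$ the tuple $\B(\varepsilon,\xi)$, where $\xi$ is the parameter of $U$ at $\alpha$. From now on constants may depend on $\varepsilon$. Until the end of Section \ref{perturbed} they do not depend on $\alpha$.

\subsection{Attraction to the cone}

\begin{proposition}\label{rankone}
For the tuple $\B^\alpha$, every input $u$ and every $t\geq0$, we have $\norm{\Phi_u(t)}\leq C$. Moreover $\Phi_u(t)$ is within $Ce^{-ct}$ of a matrix of rank one whose range lies in $\Cone\cup\{0\}$. In particular $\norm{\wedge^2\Phi_u(t)}\leq Ce^{-ct}$.
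\end{proposition}

\demo On the second summand of $\R^d$ the norm of $\Phi_u(t)$ is at most $e^{(\xi_0-\beta)t}$, and $\xi_0<\beta$. So we consider the first summand. In each factor choose the unit vector $x_l(0)$ that is most expanded at time $t$, and let $x(0)$ be the tensor product of these vectors. Put $s=\log\norm{x(t)}$ and $s_l=\log\norm{x_l(t)}\geq0$. The largest singular value is $e^s$, with image direction $x(t)\in\Cone$. The other ones are at most $\max_le^{s-2s_l}$.

Let the $n$th complete turn of this trajectory start at $X(\theta_n)$ with control $v_n$. Let $\Delta_n=\norm{v_n-v^{a(\theta_n)}}_1$, so that $\theta_{n+1}=\theta_n+\alpha+O(\Delta_n)$. Summing the inequality of Lemma \ref{growth} gives
$$
s\leq C-c_*\sum_n\Delta_n^2 .
$$
By (\ref{cohom}) we can write $r_l(X,a)=\chi_l+g^+-g$ with $g$ analytic. The increment of $\log\norm{x_l}$ during the $n$th turn is then $\chi_l+g(\theta_{n+1})-g(\theta_n)+O(\Delta_n)$. For $0<\eta\leq2$ we get
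$$
s-2s_l\leq s-\eta s_l\leq C+\sum_n\big(-c_*\Delta_n^2+C\eta\Delta_n-\eta\chi_l\big).
$$
Each term is at most $C\eta^2-\eta\chi_l$, which is negative for small $\eta$ by Lemma \ref{resonance}. The number of complete turns is at least $ct-2$.
\fin

Let $N(\theta)=F^y_y(X(\theta),a(\theta))$ be the derivative normal to $\Cone$, and let
$$
N_n(\theta)=N(\theta+(n-1)\alpha)\cdots N(\theta).
$$
All the modes are tangent to $\Cone$. So the dependence of the switching times on the initial point does not contribute to the normal derivative. Up to bounded factors, $N_n$ is thus the map induced by $\Phi_u(t)$ from $\R^d/T_{x(0)}\Cone$ to $\R^d/T_{x(t)}\Cone$, along $n$ turns of a model trajectory. Since $x(t)\in T_{x(t)}\Cone$, the norm of this map is at most $\norm{\wedge^2\Phi_u(t)}\norm{x(0)}/\norm{x(t)}$. Model trajectories stay away from $0$, so there is an integer $n_*$ such that
\begin{equation}\label{normal}
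\norm{N_{n_*}(\theta)}\leq\tfrac12\qquad\mbox{for all }\theta\in\T^k .
\end{equation}

\section{Arbitrary perturbations}\label{perturbed}

We now consider the tuples $\B(\varepsilon,\xi)+Z$, where $Z$ is any small tuple of $d\times d$ matrices. The cone $\Cone$ is no longer invariant. The constants of this section do not depend on $Z$.

\subsection{The perturbed torus}

First let $Z=0$. By (\ref{normal}), the operators
$$
\hat y\longmapsto N\hat y-\hat y^+\qquad\mbox{and}\qquad \hat P_y\longmapsto N^T\hat P_y^+-\hat P_y
$$
are inverted by geometric series in all sufficiently narrow strips. We extend $U$ to the unrestricted system by taking $y=0$ and solving $E_3=0$ for $P_y$. The other equations still hold, because $F^y(\varphi,0,a,\xi)$ vanishes identically.

For the same reason $\mathcal L$ is block triangular:
\begin{itemize}
\item the $y$-component of (\ref{l1}) is $N\hat y-\hat y^+$, and it determines $\hat y$;
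\item the $\varphi$-component of (\ref{l1}), together with (\ref{l2}) and (\ref{l4}), then determines $(b,\hat a,\hat P_\varphi)$ through the operator $\mathcal L$ of the restricted system;
\item finally (\ref{l3}) determines $\hat P_y$.
\end{itemize}
In the definition of $\mathsf M$ one finds $\hat y=0$, so this matrix is the same as for the restricted system. The extended torus is therefore nondegenerate, of some positive width.

For small $Z$, Proposition \ref{persistence} now gives a stationary torus at distance $O(\abs Z)$ from the previous one. We keep for it the notations $X,a,w,W,G,\delta$ and the notion of model trajectory. The matrix $N$ remains that of the case $Z=0$. The parameter of this torus is $\xi(\alpha,Z)$, and the corresponding tuple is
$$
\B^{\alpha,Z}=\B(\varepsilon,\xi(\alpha,Z))+Z=\B^\alpha+O(\abs Z).
$$
For $Z=0$, the function $v\mapsto G(X(\theta),v)$ and the $\zeta_i$ are those of the restricted system. By continuity, for small $Z$, the properties (P1)--(P3) hold with doubled bounds, and the Fourier coefficients of Lemma \ref{resonance} are still nonzero.

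\subsection{A Lyapunov inequality near the torus}

Consider a turn that starts at $z=X(\theta)+(0,\nu)$ with control $v$. Put $\Delta=\norm{v-v^{a(\theta)}}_1$, and call $\varrho=\abs\nu+\Delta$ the \emph{deviation} of the turn.

\begin{proposition}\label{local}
There exists $y_*>0$ such that, for small $Z$, some function $V(z)$, bounded on $\{\abs y\leq y_*\}$ uniformly in $Z$, satisfies
$$
r(z,v)+V(F(z,v))-V(z)\leq-c\,\varrho^2
$$
for every $z$ with $\abs y\leq y_*$ and every control $v$. On the torus, $V(X(\theta))=w(\theta)$, and $V$ is smooth.
\end{proposition}

\demo By (\ref{stationary}) the derivative $G_y$ is $O(\varrho)$. With Lemma \ref{growth} this gives
$$
G(z,v)\leq-c_*\Delta^2+C\abs\nu(\abs\nu+\Delta)\leq-\tfrac12c_*\Delta^2+C_1\abs\nu^2 .
$$
Let $q(z)=\sum_{0\leq n<n_*}\abs{N_n(\theta)\nu}^2$, and write $F(z,v)=X(\theta')+(0,\nu')$. The vector $\nu'$ vanishes when $\varrho=0$. If $Z=0$, it vanishes as soon as $\nu=0$. Hence
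$$
\theta'=\theta+\alpha+O(\varrho),\qquad \nu'=N(\theta)\nu+O\big((\abs\nu+\abs Z)\varrho\big).
$$
By (\ref{normal}), and since $\varrho$ is bounded,
$$
q(F(z,v))-q(z)\leq-\tfrac34\abs\nu^2+C(\abs\nu+\abs Z)\varrho^2 .
$$
It suffices to take $V=W+2(C_1+1)q$, and then $y_*$ and $Z$ small.
\fin

\subsection{A global inequality}

Let $\mathcal N$ be the conic neighbourhood $\{\abs y\leq y_*\}$ of $\Cone$. Trajectories can leave $\mathcal N$, but each excursion costs a definite amount.

\begin{proposition}\label{global}
There exists $T_1>0$ such that the following holds for small $Z$. Let $x(\cdot)$ be a nonzero trajectory of $\B^{\alpha,Z}$, and $t\geq0$. For some $m\geq0$ one can remove from $[0,t]$ a family of $m+1$ intervals of length at most $T_1$, so that $x$ lies in $\mathcal N$ on the remaining intervals and
\begin{equation}\label{loss}
\norm{x(t)}\leq C\,2^{-m}\exp\Big(-c\sum\varrho_n^2\Big)\norm{x(0)} .
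\end{equation}
The sum runs over the complete turns of the remaining intervals. Moreover $\norm{\wedge^2\Phi_u(t)}\leq Ce^{-ct}$ for all inputs.
\end{proposition}

\demo By Proposition \ref{local} there is $C_0$ such that, if $x([t',t])\subset\mathcal N$, then
\begin{equation}\label{inside}
\norm{x(t)}\leq C_0\exp\Big(-c\sum\varrho_n^2\Big)\norm{x(t')} .
\end{equation}
We take $C_0$ larger than twice the bound on $\norm{\Phi_u(t)}$ in Proposition \ref{rankone}.

Outside the interior of $\mathcal N$ we have $\dist(x,\Cone)\geq c\norm x$. On the other hand, Proposition \ref{rankone} and Gronwall's lemma give, for $t'\geq T_1$,
$$
\dist(x(t'),\Cone)\leq\big(Ce^{-cT_1}+C(T_1)\abs Z\big)\norm{x(t'-T_1)} .
$$
Choose $T_1$ large and then $Z$ small. We obtain
\begin{equation}\label{outside}
\norm{x(t')}\leq\frac1{2C_0}\norm{x(t'-T_1)}\qquad\mbox{if } t'\geq T_1\mbox{ and } x(t')\notin\operatorname{int}\mathcal N .
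\end{equation}
The same choice ensures, for all inputs, that $\norm{\Phi_u}\leq C_0$ on $[0,T_1]$ and $\norm{\wedge^2\Phi_u(T_1)}\leq\frac12$. The last assertion follows by submultiplicativity.

Now let $[t',t]$ be the longest interval ending at $t$ on which $x$ lies in $\mathcal N$, with $t'=t$ if $x(t)\notin\mathcal N$. If $t'<T_1$, we remove $[0,t']$ and stop. Otherwise we remove $[t'-T_1,t']$, apply (\ref{inside}) and (\ref{outside}), and start again from the time $t'-T_1$. This gives (\ref{loss}) with $C=C_0^2$.
\fin

\section{The limit sets and the periodic inputs}\label{limitsets}

\begin{theorem}\label{main}
Let $k\geq1$, $d\geq2^{k+1}$ and $p\geq2$. There exists a compact set $\mathcal E\subset\mathcal M(d;\R)^p$ of positive Lebesgue measure such that, for every $\B\in\mathcal E$, the system defined by $\B-\lambda(\B)I$ has the following properties.
\begin{enumerate}
\item There is a norm on $\R^d$ that is nonincreasing along all trajectories.
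\item There is a set $\mathcal T\subset\R^d\setminus\{0\}$, homeomorphic to $\T^{k+1}$, such that for every input $u$ and every $x\in\R^d$
$$
\Omega_u(x)=R\,\mathcal T\qquad\mbox{for some } R\geq0 .
$$
\item Some trajectory contained in $\mathcal T$ is generated by a switching signal that has a dwell time and is quasi-periodic with $k+1$ frequencies. This signal is extremal.
\item No periodic input is extremal. More precisely, for each $\kappa>2+2/k$ there is $c>0$ such that every input of period $T\geq1$ satisfies
$$
\lambda(u)\leq-c\,T^{-\kappa} .
$$
\item There exist $C>0$ and switching signals of arbitrarily large periods $T$ such that $\lambda(u)\geq-C\,T^{-2-2/k}$.
\end{enumerate}
\end{theorem}

\demo The map $\xi\mapsto\B(\varepsilon,\xi)$ is affine and injective. Let $Z$ range over a small closed ball in a subspace complementary to the direction of its image, and put
$$
\mathcal E=\{\B^{\alpha,Z}+sI;\ \alpha\in\mathcal D,\ Z\mbox{ in this ball},\ \abs s\leq1\}.
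$$
This set is compact. By (P2), for each $Z$ the map $\alpha\mapsto\xi'(\alpha,Z)$ is bi-Lipschitz, so its image has positive measure in $\R^k$. The parameter $s$ moves $\xi_0$ through an interval. By Fubini's theorem $\mathcal E$ has positive measure.

It remains to prove the five properties for a fixed tuple $\B^{\alpha,Z}$. Properties 1 and 3 will show in particular that $\lambda(\B^{\alpha,Z})=0$.

\vskip 0.2cm
\noindent\emph{Property 1.} By (\ref{loss}), $\sup_{u,t}\norm{\Phi_u(t)x}$ is finite. It is the required norm.

\vskip 0.2cm
\noindent\emph{Property 2.} Let $\widetilde{\mathcal T}$ be the union of the model trajectories in the covering, and let $\mathcal T$ be its image in $\R^d$. By (P3), $\widetilde{\mathcal T}$ is the graph of a continuous map $(\tau,\varphi)\mapsto(s,y)$ defined on $\T^{k+1}$.

Consider a trajectory that does not tend to $0$. By Property 1 it stays away from $0$. Hence the integer $m$ in (\ref{loss}) is bounded independently of $t$, and the trajectory eventually stays in $\mathcal N$. Choose any lift of this final part. Let its $n$th turn start at $(s_n,z_n)$, with $z_n=X(\theta_n)+(0,\nu_n)$.

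By Proposition \ref{local}, $s_n+V(z_n)$ decreases to a finite limit $\log R$, and $\varrho_n\to0$. Thus $\theta_{n+1}-\theta_n\to\alpha$. The set of limit points of $(\theta_n)$ is closed, nonempty and invariant under the translation by $\alpha$, so it is the whole of $\T^k$. The $n$th turn is asymptotic to the model turn issued from $X(\theta_n)$, translated by $\log R$ in the variable $s$. The limit set of the lift is therefore the corresponding translate of $\widetilde{\mathcal T}$, and $\Omega_u(x)=R\,\mathcal T$.

Apply this to the other lifts of a model trajectory. It shows that each element of $\Gamma$ maps $\widetilde{\mathcal T}$ onto one of its translates in $s$. Since $\Gamma$ does not change $s$, it preserves $\widetilde{\mathcal T}$. So $\mathcal T$ is homeomorphic to $\T^{k+1}/\Gamma$, which is a torus of dimension $k+1$.

\vskip 0.2cm
\noindent\emph{Property 3.} The model trajectories lie in $\mathcal T$, and the durations $\delta_j$ are bounded below. By (\ref{cohom}), the duration of the model turn issued from $X(\theta)$ can be written
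\begin{equation}\label{roof}
\bar\Theta+g(\theta+\alpha)-g(\theta),
\end{equation}
with $\bar\Theta$ constant and $g$ analytic. The motion on $\widetilde{\mathcal T}$ is therefore conjugate to the linear flow with frequencies $(2\pi,\alpha)/\bar\Theta$, and the mode changes along four analytic hypersurfaces.

\vskip 0.2cm
\noindent\emph{Property 4.} We first record that the sequence of durations is not close to being periodic. Let $\psi\in[-\pi/2,\pi/2]^k$. The function $\delta(\cdot+\psi)-\delta$ has Lipschitz constant at most $C\abs\psi$. Its supremum is at least $c\abs\psi$, because the coefficients of $e^{2i\theta_l}$ in $\delta$ are nonzero. By minimality of the translation by $\alpha$, there is an integer $n_0$ such that
\begin{equation}\label{aperiodic}
\max_{1\leq n\leq n_0}\abs{\delta(\theta+n\alpha+\psi)-\delta(\theta+n\alpha)}\geq c\abs\psi
\end{equation}
for all $\theta$ and all such $\psi$. We fix a constant $A$ that is large in terms of $n_0$, $k$ and $T_1$.

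Let $u$ have period $T\geq1$, and let $\ell>-\lambda(u)$. We must show that $\ell\geq cT^{-\kappa}$, so we may assume that $\ell T^2$ is small. Some trajectory satisfies $\norm{x(t)}\geq e^{-\ell t}\norm{x(0)}$ for arbitrarily large $t$. For such $t$, (\ref{loss}) gives $m+\sum\varrho_n^2\leq C\ell t$. Cut $[0,t]$ into windows of length $AT$. At least half of them meet no removed interval, and on one of those $\sum\varrho_n^2\leq C\ell T$. This window contains $O(T)$ turns, so by the Cauchy--Schwarz inequality
\begin{equation}\label{mu}
\sum\varrho_n\leq\mu:=CT\sqrt\ell .
\end{equation}

Number the complete turns of the window from $0$, and let $t_n$ be their starting times. By (\ref{roof}),
$$
\theta_{n+1}=\theta_n+\alpha+O(\varrho_n),\qquad t_{n+1}-t_n=\bar\Theta+g(\theta_{n+1})-g(\theta_n)+O(\varrho_n).
$$
Let $u^*$ be the signal of the model trajectory issued from $X(\theta_0)$ at time $t_0$. Summing these relations shows that $\theta_n$ and $t_n$ are within $O(\mu)$ of the values they have on that trajectory. Since $u_i\,dt=v_i\,d\tau/\tilde g_i$, it follows that $u-u^*$ has $L^1$ norm $O(\mu)$ on each unit interval covered by these turns.

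As $u$ is $T$-periodic, $u^*(\cdot+T)-u^*$ satisfies the same bound wherever both times are covered. Now $u^*$ has a dwell time and $\mu$ is small. Hence the translation by $T$ matches its switching times $b_j$ one to one, up to $O(\mu)$. In other words there is an integer $q$, with $1\leq q\leq CT$, such that
$$
b_{j+q}=b_j+T+O(\mu)
$$
whenever $b_j$ and $b_j+T$ lie in these turns, the first and last ones excepted.

By Dirichlet's principle there is an integer $h\in[1,4^k]$ such that $hq\alpha$ is congruent modulo $2\pi\Z^k$ to some $\psi\in[-\pi/2,\pi/2]^k$. Apply the last relation $4h$ times, which the choice of $A$ allows. This shifts the index of the turns by $hq$, and gives
$$
\abs{\delta(\theta_0+n\alpha+\psi)-\delta(\theta_0+n\alpha)}\leq C\mu\qquad\mbox{for } 1\leq n\leq n_0 .
$$
By (\ref{aperiodic}) and (\ref{dio2}) we get $\mu\geq c\abs\psi\geq cT^{-b}$ for any fixed $b>1/k$. By (\ref{mu}) this means $\ell\geq cT^{-2-2b}$, as required.

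\vskip 0.2cm
\noindent\emph{Property 5.} Let $\Psi(\theta)$ be the transition matrix of the model turn issued from $X(\theta)$. It is analytic in $\theta$. Consider the skew product
$$
(\theta,\alpha',[x])\longmapsto(\theta+\alpha',\alpha',[\Psi(\theta)x]),
$$
whose fibre is the projective space. For $\alpha'=\alpha$ the initial directions of the model trajectories form an invariant section. By the last assertion of Proposition \ref{global}, the fibre derivative of the $n$th iterate along this section is $O(e^{-cn})$. The $n$th iterate of the inverse base map has Lipschitz constant $O(n)$.

We use the $C^r$ section theorem \cite{HPS}: a smooth fibre contraction of rate $\kappa_1$, over a diffeomorphism whose inverse has Lipschitz constant $\kappa_2\geq1$, has a unique invariant section, which is $C^r$ if $\kappa_1\kappa_2^r<1$. Applied to a large iterate near the above section, it gives an invariant section of class $C^2$ in $(\theta,\alpha')$, for $\alpha'$ close to $\alpha$.

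Let $\Lambda(\alpha')$ be the mean over $\theta$ of $\log(\norm{\Psi(\theta)x}/\norm x)$ along this section. This function is $C^2$, vanishes at $\alpha$, and is nonpositive by Property 1. Hence $\Lambda(\alpha')\geq-C\abs{\alpha'-\alpha}^2$. By Dirichlet's theorem, for infinitely many $q$ there is $\alpha'\in(2\pi/q)\Z^k$ with $\abs{\alpha'-\alpha}\leq Cq^{-1-1/k}$. On some orbit of the translation by $\alpha'$, the average of the above logarithm is at least $\Lambda(\alpha')$. Concatenating the signals of the $q$ model turns of this orbit gives a periodic switching signal. Its period is comparable to $q$, and $\lambda(u)\geq-Cq^{-2-2/k}$.
\fin

\section{Applications}\label{applications}

Bochi and Morris \cite{BM} prove that, for $d\leq3$, a linear switched system is uniformly exponentially stable as soon as all its trajectories with periodic or constant inputs tend to $0$. Together with Theorem \ref{main} this settles the question of almost sure periodicity in every dimension.

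\begin{theorem}\label{threshold}
Let $p\geq2$. The set of tuples of $\mathcal M(d;\R)^p$ that have no periodic extremal input is empty if $d\leq3$, and contains a compact set of positive Lebesgue measure if $d\geq4$.
\end{theorem}

\demo Let $d\leq3$ and normalize so that $\lambda(\B)=0$. If no periodic input were extremal, the theorem of Bochi and Morris would give $\lambda(\B)<0$. For $d\geq4$ apply Theorem \ref{main} with $k=1$.
\fin

\noindent{\bf Remarks}
\begin{enumerate}
\item Take $d=4$ and $p=2$. The pairs $\B-\lambda(\B)I$, with $\B\in\mathcal E$, consist of Hurwitz matrices that share a non strict Lyapunov norm. They are exponentially stable for each periodic input, but fail to be asymptotically stable for a signal that is regular in the sense of \cite{BJ}. Their projection along the direction $(I,I)$ has positive measure. So the counterexamples to the question of \cite{SWMWK} fill a part of positive $31$-dimensional measure of the boundary of stability.
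\item For a finite set of matrices in discrete time, products of length at most $n$ approximate the joint spectral radius faster than any power of $1/n$ \cite{Mor10}. Properties 4 and 5 show that this has no continuous-time counterpart, even for almost every system. In dimension four the exponent is exactly $4$ on a set of positive measure, and in large dimension it can be arbitrarily close to $2$.
\item The proof uses the freedom to move the switching times continuously, so it says nothing about Maesumi's conjecture in discrete time. We also do not know whether the bound $d\geq2^{k+1}$ is optimal for $k\geq2$.
\end{enumerate}

\end{document}
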